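\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\title{On invisibility in electromagnetism with isotropic media: the sharp integrability exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\curl}{\nabla \! \times \!}
\newcommand{\diver}{\nabla \cdot}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Va}{\mathcal{V}}
\newcommand{\Ka}{\mathcal{K}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Aa}{\mathcal{A}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\textbf{Proof:}} {\hspace{\stretch{1}}$\Box$}

\begin{document}

\maketitle

\begin{abstract}
We prove that, at any fixed frequency, a perfectly conducting ball can be made exactly invisible by an isotropic, lossless and non-magnetic coating whose permittivity is positive and satisfies $\eps, 1/\eps \in L^p$ for every $p<2$. We also prove that no isotropic coating does this with $p=2$. In particular, non-singular isotropic media never cloak, however rough they are. The second result also holds with local data, if the inaccessible part of the boundary is flat or spherical.
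\end{abstract}

\section*{Introduction}
Consider an isotropic body occupying a bounded Lipschitz domain $U \subset \R^3$. Its permittivity $\eps$, permeability $\mu$ and conductivity $\sigma$ are scalar functions, and it may contain a perfect conductor $D$. Put $\gamma = \eps + i\sigma/\omega$. At frequency $\omega>0$ the electric and magnetic fields satisfy
\begin{equation}\label{eq:ME}
\left\{
\begin{array}{l}
\curl H + i\omega\gamma E = 0\\
\curl E - i\omega\mu H = 0
\end{array}
\right.
\end{equation}
in $U \setminus D$, and the tangential part of $E$ vanishes on $\partial D$. We use units in which the vacuum has $\eps=\mu=1$.

Measurements are taken on an open set $\Gamma \subset \partial U$. They are modeled by the \emph{Cauchy data set restricted to $\Gamma$}. This set consists of the pairs $(N \times E, N\times H|_\Gamma)$, where $N$ is the outward normal and $(E,H)$ runs over the solutions of finite energy such that $N\times E$ is supported in $\overline\Gamma$.

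For regular coefficients, the uniqueness theorems for the inverse problem imply that a body with the Cauchy data of the vacuum is empty. The cloaks of transformation optics escape this conclusion by being both anisotropic and singular. In this paper we ask whether anisotropy is really needed. The answer turns out to depend on the integrability of $\eps$ and $1/\eps$, and not on their smoothness.

\begin{definition}\rm
Let $1 \le p \le \infty$. We say that $(\eps,\mu,\sigma,D)$ is an \emph{isotropic medium of class $L^p$} if $\eps,\mu$ are positive and
\begin{itemize}
\item[(i)] $\eps$ and $1/\eps$ belong to $L^p(U)$, and are bounded near $\partial U$;
\item[(ii)] $\mu$, $1/\mu$ and $\sigma/\eps$ belong to $L^\infty(U)$, and $\sigma \ge 0$;
\item[(iii)] $D$ is a conductor, possibly empty, in the sense of Subsection \ref{sec:geometry}.
\end{itemize}
A \emph{reference medium} is one with $\sigma=0$ and $D=\emptyset$ whose coefficients $\eps,\mu$ are positive and Lipschitz on $\overline U$.
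\end{definition}

\begin{definition}\rm
A measurable set $Z \subset U$ is \emph{shielded} by a medium if every element of its restricted Cauchy data set comes from a solution with $E=0$ almost everywhere in $Z$.
\end{definition}

The electric properties of a shielded set can be changed without destroying any of these solutions. Our first result says that a medium of class $L^2$ which looks like a reference medium cannot hide anything in this way.

\begin{theorem}\label{th:visible}\rm
Let $\omega>0$. Assume either that $\Gamma=\partial U$, or that $U$ is partially flat or partially spherical with accessible part $\Gamma$. Suppose that an isotropic medium $(\eps,\mu,\sigma,D)$ of class $L^2$ has the same Cauchy data set restricted to $\Gamma$ as some reference medium. Then $D=\emptyset$, $\sigma=0$ almost everywhere, and every shielded set has measure zero.
\end{theorem}

The geometric terms are those of \cite{Ca}, and we recall them in Subsection \ref{sec:geometry}. The theorem applies to all measurable coefficients that are bounded above and below, so no composite of finitely many ordinary isotropic materials is a perfect cloak. In the partially flat case $D$ may be a bump on the inaccessible plane, so exact ground-plane cloaks are excluded too.

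Our second result shows that the exponent $2$ cannot be lowered.

\begin{theorem}\label{th:cloak}\rm
Let $\omega>0$ and $0<r_0<r_1$, and let $D=\{|x|\le r_0\}$. There is a positive function $\eps$, equal to $1$ for $|x|>r_1$, such that
\[ \int_{|x|<r_1} (\eps^p + \eps^{-p})\,dx<\infty \qquad \mbox{for all } 1\le p<2, \]
with the following property. In every bounded Lipschitz domain $U$ containing $\{|x|\le r_1\}$, the medium $(\eps,1,0,D)$ has the same Cauchy data set on $\partial U$ as the vacuum.
\end{theorem}

The ball may be arbitrarily large compared with the wavelength, and the coating arbitrarily thin. Any object can be enclosed in the conductor. The functions $\eps$ and $1/\eps$ are locally bounded away from the sphere $|x|=r_1$.

\begin{corollary}\rm
Let $\omega>0$, $1\le p\le\infty$, and let $D\subset U$ be a closed ball. There is an isotropic medium of class $L^p$ with conductor $D$ and with the Cauchy data set of the vacuum if and only if $p<2$.
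\end{corollary}

Theorem \ref{th:visible} does not assert that $\eps$ and $\mu$ coincide with the reference coefficients. We do not know whether they must, even when they are bounded above and below. The coating in Theorem \ref{th:cloak} depends on the frequency.

The inverse problem for (\ref{eq:ME}) was posed in \cite{SIsCh}. Uniqueness from data on the whole boundary was proved in \cite{OPS} for $C^3$ coefficients, in \cite{CZ} for $C^1$ coefficients and in \cite{Pi} for Lipschitz ones. Isakov's reflection argument \cite{I} was adapted to local Maxwell data in \cite{COSa}, and Caro \cite{Ca} obtained uniqueness and stability for $C^{1,1}$ coefficients in that setting. These works use exponentially growing solutions and need derivatives of both media. For the conductivity equation, uniqueness has recently been extended below the Lipschitz class \cite{Liu,CJLT}, but it fails for bounded measurable scalar conductivities in dimension three \cite{OAI}. The construction in \cite{OAI} also shows that unique continuation fails for such conductivities. Our proof of Theorem \ref{th:visible} uses neither special solutions nor unique continuation for the unknown medium.

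Singular anisotropic cloaks were introduced in \cite{GLU} and \cite{PSS}, and were analyzed for Maxwell's equations in \cite{GKLU}. It is pointed out there that the uniqueness theorems do not exclude unbounded isotropic cloaks. Approximate cloaking by positive isotropic coefficients was obtained by homogenization in \cite{GKLU2,GT}, and by canceling finitely many scattering coefficients in \cite{AKLLY}. We are not aware of an earlier exact cloak for (\ref{eq:ME}) with positive isotropic coefficients. For the planar conductivity equation, the degeneracy that separates visibility from invisibility was studied in \cite{ALP} by quasiconformal methods.

To prove Theorem \ref{th:visible} we follow the Gram determinant of many solutions across a family of spheres. This device comes from the work of Li and Wang \cite{LW} on solutions of polynomial growth. The leading term in Weyl's law does not see a scalar weight, so the determinant decays at least as fast as in the vacuum. It decays strictly faster if the fields avoid a set of positive measure. The same exponent $2$ appears, also through estimates on spheres, in the regularity theory of Bella and Sch\"affner \cite{BS}.

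To prove Theorem \ref{th:cloak} we cancel the scattered field by successive shells of thin, closed, insulated dielectric wires. It is known from \cite{CS,MS} that thin high-contrast structures approximate non-local interactions. Here we need a quantitative form of this fact. An error of size $\delta$ is corrected by wires of radius $\delta$, with $\eps$ roughly $\delta^{-1}$ in the wire and roughly $\delta$ in its sheath. The cost in $L^p$ is about $\delta^{2-p}$.

Section 1 contains the preliminaries. Theorem \ref{th:visible} is proved in Section 2 and Theorem \ref{th:cloak} in Section 3. The two proofs are independent.

\section{Preliminaries}

\subsection{About the geometry}\label{sec:geometry}
The domain $U$ is \emph{partially flat} if it lies in an open half-space, and the intersection of $\partial U$ with the bounding plane has non-empty relative interior $\Gamma_0$. It is \emph{partially spherical} if the same holds with a ball in place of the half-space, and some point of the bounding sphere is not in $\overline U$. In both cases $\Gamma=\partial U\setminus\overline{\Gamma_0}$. For full data we put $\Gamma_0=\emptyset$.

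A \emph{conductor} is a set $D=\overline O\cap\overline U$, where $O$ is a bounded open set with smooth boundary, $\overline O\cap\overline\Gamma=\emptyset$, and $\partial O$ is transversal to $\Gamma_0$. A non-empty conductor has positive measure.

We identify vector fields with $1$-forms. The system (\ref{eq:ME}) is conformally invariant: if the metric is multiplied by $c^2$, the same $1$-forms solve it with coefficients $\gamma/c$ and $\mu/c$. Consider the inversion about a point of the sphere outside $\overline U$, followed by a reflection to restore the orientation. It turns a partially spherical domain into a partially flat one, and it preserves the hypotheses and the conclusion of Theorem \ref{th:visible}; compare \cite[Section 3]{Ca}. So we shall not need to consider the spherical case again.

\subsection{The functional spaces}
Let $X(U)$ be the closure of the smooth fields on $\overline U$ that vanish near $D$, in the norm
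\[ \Big( \int_U \eps|E|^2+|\curl E|^2 \Big)^{1/2}. \]
A \emph{solution} is a pair $F=(E,H)$ with $E\in X(U)$, $H=\curl E/(i\omega\mu)$ and
\begin{equation}\label{eq:weak}
\int_U \mu^{-1}\,\curl E\cdot\curl\overline\varphi-\omega^2\gamma E\cdot\overline\varphi=0,
\qquad \varphi\in C_0^\infty(U\setminus D;\mathbb{C}^3).
\end{equation}
This is the usual notion when $\eps$ and $1/\eps$ are bounded. The solutions form a Hilbert space. Near $\overline\Gamma$ both fields are in $H(\mathrm{curl})$, so the Cauchy data are defined and depend continuously on the solution. For a medium of class $L^2$, H\"older's inequality gives
\begin{equation}\label{es:holder}
\|E\|_{L^{4/3}}+\|\eps E\|_{L^{4/3}}\le C\|\eps^{1/2}E\|_{L^2},
\qquad \|\eps^{1/2}\Phi\|_{L^2}\le C\|\Phi\|_{L^4}.
\end{equation}

Functions and fields on a Lipschitz open set $\Sigma$ will be extended in the standard way, by a partition of unity and pull-back under bi-Lipschitz reflections. For fields, this preserves the conditions $H\in L^2$ and $\curl H\in L^{4/3}$. For a function $v$, the extension $\tilde v$ satisfies
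\begin{equation}\label{eq:extension}
\nabla\tilde v=\mathbf{1}_\Sigma\nabla v+\mathbf{1}_{\Sigma^c}(R_1\nabla v+R_0v),
\end{equation}
where $R_0,R_1$ are linear operators bounded on every $L^r$.

\subsection{Weyl's law with rough weights}
For a compact operator $K$, let $n(\lambda;K)$ be the number of its singular values that are at least $1/\lambda$. This is the largest dimension of a subspace on which $\|x\|\le\lambda\|Kx\|$. On the unit sphere $S^2$ let $P=\Delta^{-1}\mathrm{div}$, so that $P\nabla u$ is $u$ minus its mean.

\begin{lemma}\label{le:weyl}\rm
If $b,c\in L^4(S^2)$, then $bPc$ is compact on $L^2$ and
\[ \lim_{\lambda\to\infty}\lambda^{-2}\,n(\lambda;bPc)=\frac1{4\pi}\int_{S^2}|bc|^2. \]
\end{lemma}

\begin{proof}
For smooth $b,c$ this is the Weyl formula of Birman and Solomyak \cite{BiS} for a classical pseudodifferential operator of order $-1$. Its principal symbol has the single non-zero singular value $|bc|/|\xi|$. Cwikel's estimate \cite{Cw}, applied in charts, says that the $j$-th singular value of $b(1-\Delta)^{-1/4}$ is at most $C\|b\|_{L^4}j^{-1/4}$. Hence the $j$-th singular value of $bPc$ is at most $C\|b\|_{L^4}\|c\|_{L^4}j^{-1/2}$. The general case follows by approximation in $L^4$ and Ky Fan's inequality
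\begin{equation}\label{es:fan}
n(\lambda;K+K')\le n\big(\lambda/(1-\theta);K\big)+n(\lambda/\theta;K'),\qquad 0<\theta<1.
\end{equation}
\end{proof}

\section{The medium is of class $L^2$}
Throughout this section we assume the hypotheses of Theorem \ref{th:visible}. Fix $y\notin\overline U$, lying on the bounding plane if $U$ is partially flat. The coordinate $t=\log|x-y|+\mathrm{const}$ identifies $\R^3\setminus\{y\}$ conformally with the cylinder $S^2\times\R$. We work with the product metric and absorb the conformal factor into the coefficients. Choose the constant and $a>0$ so that $0<t<a$ on $\overline U$.

For full data let $M=S^2\times(0,a+1)$ and $m=2$. In the partially flat case let $M$ be the half of this cylinder that contains $U$, and let $m=1$. In both cases the cross-section of $M$ has area $2\pi m$. The components of a field $E$ along $S^2$ and along $\R$ are denoted by $E_\top$ and $E_\perp$.

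Extend the reference coefficients to positive Lipschitz functions on $S^2\times[0,a+1]$. We take them equal to $1$ near $t=0$ and, if $m=1$, even with respect to the equator.

\subsection{Solutions that decay slowly}

\begin{lemma}\label{le:slow}\rm
The reference medium has linearly independent solutions $F_1,F_2,\dots$ in $M$, with tangential electric field zero on $\partial M\setminus\{t=0\}$, such that every $F$ in the span of $F_1,\dots,F_j$ satisfies
\[ \int_M|F|^2\le C\tau_j^3\,e^{2a\tau_j}\int_{M\cap\{t>a\}}|F|^2,
\qquad \tau_j=(1+o(1))\sqrt{j/m}. \]
\end{lemma}

\begin{proof}
Let $m=2$. We prescribe $E_\top=f$ at $t=0$ and $E_\top=0$ at $t=a+1$, where $f$ is a sum of tangential spherical harmonics of degree at most $l$. These $f$ form a space of dimension $2l(l+2)$. By the Fredholm alternative, the problem is solvable if $f$ satisfies a finite set of linear conditions independent of $l$. The solution can be chosen linear in $f$, with $\|F\|_{L^2(M)}\le Cl\|f\|_{L^2}$.

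It is smooth near $t=0$. Since the coefficients are Lipschitz, the curl and the divergence of $E$ and $H$ are bounded pointwise by $C|F|$. Thus $F\in H^1_{\rm loc}$ and
\[ \partial_tF=\mathcal{D}F+R,\qquad \|R(t)\|\le C\|F(t)\|, \]
with norms in $L^2(S^2)$. Here $\mathcal{D}$ is the symmetric operator that acts on each of the two fields by $\mathcal{D}(E_\top,E_\perp)=(\nabla E_\perp,-\mathrm{div}\,E_\top)$. Following Agmon and Nirenberg \cite{AN}, put $\beta(t)=\langle\mathcal{D}F,F\rangle/\|F\|^2$. As long as $F(t)\ne0$,
\[ \beta'=\frac{2\|\mathcal{D}F-\beta F\|^2+2\,\mathrm{Re}\,\langle\mathcal{D}F-\beta F,R\rangle}{\|F\|^2}\ge-C,
\qquad (\log\|F\|)'\ge\beta-C. \]
At $t=0$ both $E_\top$ and $H_\perp$ have degree at most $l$, so $|\beta(0)|\le l+1$. Therefore $\|F(t)\|\ge ce^{-lt}\|f\|$ for $0<t<a+1$. This gives the inequality with $l$ in place of $\tau_j$. It remains to choose a basis of the admissible data, ordered by degree.

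If $m=1$, we use only the data $f$ that are odd under pull-back by the reflection in the equator, and we replace $E$ by its odd part. Its tangential trace then vanishes on the lateral boundary of $M$. Rotation by a right angle exchanges odd and even tangential fields, so these data form a space of dimension $l(l+2)$.
\end{proof}

\subsection{Relating the boundary measurements with the interior}
Let $Z_0$ be a shielded set, possibly empty. To each reference solution in $U$ we assign the solution of least norm for the unknown medium that has the same Cauchy data and satisfies $E=0$ in $Z_0$. This map is linear, and it is bounded by the closed graph theorem.

Apply it to $F_j|_U$ and leave $F_j$ unchanged in $M\setminus U$. Since the Cauchy data match, we obtain solutions in $M$ for the medium which is the unknown one in $U$ and the reference one outside. From now on $\eps,\mu,\sigma$ denote its coefficients. Let $V_n$ be the span of the first $n$ of these solutions, and let $V=\bigcup V_n$.

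Test (\ref{eq:weak}) with $\zeta(t)E$, where $\zeta=0$ near $t=0$ and $\zeta=1$ from some level below $\overline U$ onwards. The imaginary part expresses $\int\sigma|E|^2$ through the fields on the support of $\zeta'$. The same expression vanishes for the reference solution. Hence $\sigma E=0$ for every $F\in V$. These fields therefore solve (\ref{eq:ME}) with $\gamma=\eps$, and
\[ E=0\ \mbox{ in }\ Z:=Z_0\cup D\cup\{\sigma>0\}. \]
We have to prove that $Z$ has measure zero.

Let $\Ka$ be the closure of the complement of $M\setminus D$ in $S^2\times(0,a+2)$. We extend the fields by zero, and the coefficients by one, to $\Ka$. Put
\begin{gather*}
M_t=S^2\times(t,a+2),\\
\Sigma_t=\{\vartheta\in S^2:(\vartheta,t)\notin\Ka\},\qquad Z_t=\{\vartheta\in S^2:(\vartheta,t)\in Z\},
\end{gather*}
and define on $V$ the Hermitian forms
\[ \En_t(F)=\int_{M_t}\eps|E|^2+\mu|H|^2,\qquad
\Sl_t(F)=\int_{S^2\times\{t\}}\eps|E|^2+\mu|H|^2. \]
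The form $\En_t$ is positive definite for $t\le a$. Let $\det_n\En_t$ be its determinant in a fixed basis of $V_n$. By Lemma \ref{le:slow} and the min-max principle, the $j$-th eigenvalue of $\En_0$ relative to $\En_a$ is at most $C\tau_j^3e^{2a\tau_j}$. Consequently
\begin{equation}\label{es:upper}
\limsup_{n\to\infty}n^{-3/2}\log\frac{\det_n\En_0}{\det_n\En_a}\le\frac43\,a\,m^{-1/2}.
\end{equation}

\subsection{Counting solutions on one sphere}

\begin{proposition}\label{pro:count}\rm
The following holds for almost every $t\in(0,a)$. If $\Sl_t\le2\lambda\En_t$ on a subspace $V'\subset V$, then
\[ \dim V'\le(k(t)+o(1))\lambda^2,\qquad k(t)=m-\frac{|Z_t|}{4\pi}, \]
where $o(1)\to0$ as $\lambda\to\infty$, independently of $V'$.
\end{proposition}

\begin{proof}
\emph{Choice of $t$.} The electric field of each basis element of $V$ is a limit, in the norm of $X$, of smooth fields $E^j$ that vanish near $\Ka$. This follows by a partition of unity: inside $U$ it is the definition of $X(U)$, and elsewhere $\eps$ and $1/\eps$ are bounded. We choose the $E^j$ with summable errors. Then almost every $t$ has the following properties.
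\begin{itemize}
\item[(a)] On $S^2\times\{t\}$, the functions $\eps^{\pm1}$ are in $L^2$ and $\mu^{\pm1}$ are bounded.
\item[(b)] For each $F\in V$, $t$ is a Lebesgue point of $H$ and $\mu H$ with values in $L^2(S^2)$, and of $\eps E$ with values in $L^1(S^2)$. Moreover $\eps^{1/2}E^j\to\eps^{1/2}E$ in $L^2(S^2\times\{t\})$.
\item[(c)] The sphere $S^2\times\{t\}$ is transversal to the faces and edges of $\partial\Ka$.
\end{itemize}
Property (c) is a consequence of Sard's theorem. It implies that $\Sigma_t$, $M_t\setminus\Ka$ and $M_t\cap\mathrm{int}\,\Ka$ are Lipschitz open sets. Fix such a $t$. Constants may depend on it, and we write $\En=\En_t(F)$ and $\Sl=\Sl_t(F)$.

\emph{The electric energy.} Extend $E$ from $M_t$ by reflection in $t$, and cut it off away from $\overline{M_t}$. Regard the result as a field in $\R^3$ and apply the Biot--Savart operator to its curl. By (\ref{es:holder}) we obtain a linear decomposition in $M_t$,
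\[ E=\nabla u+\Phi,\qquad \|u\|_{W^{1,4/3}}+\|\Phi\|_{H^1}\le C\En^{1/2}. \]
In $M_t\cap\mathrm{int}\,\Ka$ we have $\nabla u=-\Phi$, so $u$ is in $H^2$ there. Subtract from $u$ an $H^2$ extension of this restriction, and add its gradient to $\Phi$. We may thus assume that $u=0$ in $\Ka$.

The same construction gives $E^j=\nabla u^j+\Phi^j$, with $u^j\in H^2(M_t)\subset C(\overline{M_t})$. Let $\zeta$ be a smooth function on $\R$ that increases from $0$ to $1$ within $(t,t+h)$, with $|\zeta'|\le2/h$. The field $\nabla(\zeta u^j)$ is in $H^1_0(M\setminus D)$, so by (\ref{es:holder}) it is admissible in (\ref{eq:weak}). Letting $h\to0$ we find
\[ \int_{M_t}\eps E\cdot\nabla\overline{u^j}=-\int_{S^2}\eps E_\perp\overline{u^j}. \]
Here and below, integrals over $S^2$ are taken at the level $t$. On that sphere $u^j=PE^j_\top-P\Phi^j_\top+\mathrm{mean}(u^j)$. We can let $j\to\infty$, using (b) and the boundedness of $\eps^{1/2}P\eps^{-1/2}$. Since $E_\perp=0$ in $Z_t$, the result is
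\begin{equation}\label{eq:electric}
\int_{M_t}\eps|E|^2=\int_{M_t}\eps E\cdot\overline\Phi
-\big\langle\eps^{1/2}E_\perp,\,K_1(\eps^{1/2}E_\top)+\eps^{1/2}u'\big\rangle,
\end{equation}
where $u'=-P\Phi_\top+\mathrm{mean}(u)$ and
\[ K_1=\mathbf{1}_{\Sigma_t\setminus Z_t}\,\eps^{1/2}P\eps^{-1/2},\qquad \|u'\|_{H^{3/2}(S^2)}\le C\En^{1/2}. \]

\emph{The magnetic energy.} In $M_t\setminus\Ka$ we have $H\in L^2$ and $\curl H=-i\omega\eps E\in L^{4/3}$. Extension and the Biot--Savart operator give, in this set,
\[ H=\nabla v+\Psi,\qquad \|v\|_{H^1(M_t)}+\|\Psi\|_{W^{1,4/3}(M_t)}\le C\En^{1/2}. \]
The field $\mu H=\curl E/(i\omega)$ is divergence free in $M_t$ and vanishes in $\Ka$. By (b),
\[ \int_{M_t}\mu H\cdot\nabla\overline v=-\int_{\Sigma_t}\mu H_\perp\overline v, \]
and the surface gradient of $v$ in $\Sigma_t$ is $H_\top-\Psi_\top$. The traces of $\Psi$ and $v$ are bounded in $L^{8/5}(S^2)$ by $C\En^{1/2}$. Extend $v$ from $\Sigma_t$ to $S^2$ and apply $P$ to (\ref{eq:extension}). Since $P$ maps $L^{8/5}$ into $W^{1,8/5}\subset H^{3/4}$, we obtain
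\begin{equation}\label{eq:magnetic}
\int_{M_t}\mu|H|^2=\int_{M_t}\mu H\cdot\overline\Psi
-\big\langle\mu^{1/2}H_\perp,\,K_2(\mu^{1/2}H_\top)+\mu^{1/2}v'\big\rangle,
\end{equation}
where $v'$ is linear in $F$ and
\[ K_2=\mathbf{1}_{\Sigma_t}\,\mu^{1/2}P(\mathbf{1}_{\Sigma_t}+\mathbf{1}_{\Sigma_t^c}R_1)\mu^{-1/2},
\qquad \|v'\|_{H^{3/4}(S^2)}\le C\En^{1/2}. \]

\emph{The count.} Let $K=K_1\oplus K_2$. The weights $\eps^{\pm1/2}$ are in $L^4(S^2)$, so Lemma \ref{le:weyl} applies, and they cancel in its formula. The same is true of $\mu^{\pm1/2}$. The term with $R_1$ contributes $o(\lambda^2)$, because $\mathbf{1}_{\Sigma_t}\mathbf{1}_{\Sigma_t^c}=0$. By (\ref{es:fan}),
\begin{equation}\label{es:countK}
\limsup_{\lambda\to\infty}\lambda^{-2}n(\lambda;K)\le\frac{|\Sigma_t\setminus Z_t|+|\Sigma_t|}{4\pi}\le k(t).
\end{equation}

Fix $0<\theta<1/2$. The embeddings $H^1\subset L^4$ and $W^{1,4/3}\subset L^2$ are compact in $M_t$. Hence, on a subspace of $V$ of finite codimension independent of $\lambda$, the volume integrals on the right of (\ref{eq:electric}) and (\ref{eq:magnetic}) add up to at most $\theta\En$ in absolute value.

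We also require $u'$ and $v'$ to be orthogonal to the spherical harmonics of degree at most $\lambda^{3/4}$. These are $O(\lambda^{3/2})$ conditions, and they give
\[ \|u'\|_{L^4}+\|v'\|_{L^2}\le C\lambda^{-9/16}\En^{1/2}. \]
For $F\in V'$, the terms with $u'$ and $v'$ are then at most $C\lambda^{-9/16}(\En\Sl)^{1/2}\le C\lambda^{-1/16}\En$. This is less than $\theta\En$ for large $\lambda$.

Put $\xi=(\eps^{1/2}E_\top,\mu^{1/2}H_\top)$, $\xi'=(\eps^{1/2}E_\perp,\mu^{1/2}H_\perp)$ and $\lambda'=\lambda/(1-2\theta)$. On a subspace of $V'$ of codimension $O(\lambda^{3/2})$ we have shown that $(1-2\theta)\En\le\|K\xi\|\,\|\xi'\|$. In particular $F\mapsto\xi$ is injective there, and
\[ \|\xi\|^2+\|\xi'\|^2=\Sl\le2\lambda'\|K\xi\|\,\|\xi'\|\le\lambda'^2\|K\xi\|^2+\|\xi'\|^2. \]
Thus $\dim V'\le n(\lambda';K)+O(\lambda^{3/2})$. Now use (\ref{es:countK}) and let $\theta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:visible}}
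Let $2\lambda_1\le\dots\le2\lambda_n$ be the eigenvalues of $\Sl_t$ relative to $\En_t$ on $V_n$. They are non-negative. The function $\log\det_n\En_t$ is absolutely continuous on $[0,a]$, and
\[ -\frac{d}{dt}\log{\det}_n\En_t=\sum_{j=1}^n2\lambda_j. \]
By Proposition \ref{pro:count}, for almost every $t$ we have $\lambda_j\ge(1-o(1))\sqrt{j/k(t)}$ as $j\to\infty$, uniformly in $n\ge j$. Fatou's lemma gives
\[ \liminf_{n\to\infty}n^{-3/2}\log\frac{\det_n\En_0}{\det_n\En_a}
\ge\frac43\int_0^a\Big(m-\frac{|Z_t|}{4\pi}\Big)^{-1/2}dt. \]
Comparing with (\ref{es:upper}), we see that $|Z_t|=0$ for almost every $t$. Hence $Z_0$, $D$ and $\{\sigma>0\}$ have measure zero, and $D$ is empty. \hspace{\stretch{1}}$\Box$

\section{The medium is of class $L^p$ with $p<2$}
In this section $\mu=1$ and $\sigma=0$. The equation for $E$ is then real, so it suffices to consider real fields. Write $B_r=\{|x|<r\}$ and $\La=\curl\curl\,-\,\omega^2$. For an open set $O$, let $\Va(O)$ be the space of solutions of $\La E=0$ in $L^2(O)$, with the $L^2$ norm.

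Fix a ball $B=B_R$, with $R>r_1$, such that $\omega$ is not resonant for the vacuum in $B$ or in $B\setminus D$ with perfectly conducting walls. By separation of variables, this excludes only countably many $R$. Let $G$ be the inverse of $\La$ on $H_0(\mathrm{curl};B)$. Its kernel is symmetric, smooth off the diagonal, and $O(|x-y|^{-3})$ on compact subsets of $B\times B$. Constants may depend on $\omega,r_0,r_1,R$.

\subsection{Scatterers}
Let $O\subset B_{r_1}$ be a ball or a spherical shell centered at the origin. A \emph{scatterer in $O$} consists of the following.
\begin{itemize}
\item[(i)] A medium that differs from the vacuum only in a compact set $K\subset O$, with $\eps$ and $1/\eps$ bounded. It may or may not contain the conductor $D$.
\item[(ii)] A bounded linear map $W:\Va(O)\to H_0(\mathrm{curl};B)$ such that $E+WE$ is a solution for this medium in $O$, and $\La WE=0$ in $B\setminus K$.
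\end{itemize}
The \emph{form} of the scatterer is $q(E,E')=\langle\La WE,E'\rangle$. It is bounded on $\Va(O)$, and it is symmetric by Green's formula. We write $\|q\|$ for its norm, and we identify symmetric forms with quadratic forms. For $x\notin\overline O$ and $e\in\R^3$,
\begin{equation}\label{eq:reciprocity}
(WE)(x)\cdot e=q\big(E,G(\cdot,x)e\big).
\end{equation}
In particular $|WE|\le Cd^{-3}\|q\|\,\|E\|$ at the points of $B_{r_1}$ whose distance to $O$ is at least $d$. The bare conductor is a scatterer in $B_r$ for every $r_0<r\le r_1$.

Consider scatterers $(W_1,q_1)$ in $B_r$ and $(W_2,q_2)$ in a shell $O\subset B_{r'}\setminus B_{r+d}$. Suppose that the product of the norms of $W_1:\Va(B_r)\to\Va(O)$ and $W_2:\Va(O)\to\Va(B_r)$ is at most $1/2$. For $E\in\Va(B_{r'})$, a Neumann series solves
\begin{equation}\label{eq:multiple}
E_1=E+W_2E_2\ \mbox{ in }B_r,\qquad E_2=E+W_1E_1\ \mbox{ in }O.
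\end{equation}
The union of the two media is then a scatterer in $B_{r'}$, with
\begin{equation}\label{eq:union}
WE=W_1E_1+W_2E_2,\qquad q(E,E')=q_1(E_1,E')+q_2(E_2,E').
\end{equation}

For a medium without conductor we can eliminate the gradient part of $WE$. Let $\Aa\subset H^1(B)$ be the space of divergence free fields in $H_0(\mathrm{curl};B)$, normed by $\|\curl A\|_{L^2}$. The form $b_0(A,A')=\langle\La A,A'\rangle$ is invertible on $\Aa$. Define the quadratic form
\[ \Pi(A)=\min_{u\in H^1_0(B)}\int_B(\eps-1)|A+\nabla u|^2+|\nabla u|^2, \]
which depends only on the values of $A$ in $K$. Suppose that $A\in\Aa$ satisfies
\begin{equation}\label{eq:reduced}
b_0(A,A')=\omega^2\,\Pi(E+A,A'),\qquad A'\in\Aa.
\end{equation}
Let $u$ be the minimizer for $E+A$. Testing separately with gradients and with elements of $\Aa$, we see that we may take
\begin{equation}\label{eq:reducedq}
WE=A+\nabla u,\qquad q(E,E')=\omega^2\,\Pi(E+A,E').
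\end{equation}

\subsection{Insulated wires}
We call a finite family of disjoint, simple, closed $C^{1,1}$ curves $C_k$ \emph{$h$-regular} if its total length is at most $1/h$, and every point at distance less than $h$ from its union has a unique nearest point on it. Let $N_k(\rho)$ be the $\rho$-neighborhood of $C_k$, and let $N(\rho)=\bigcup N_k(\rho)$. We assume that $h<1$ and $N(h)\subset B_{r_1}$.

Take $0<\rho<h/10$, $0<\eta\le1$ and $g_k>0$, with $\bar g:=\max g_k|C_k|\le1$. Put
\begin{equation}\label{eq:wires}
\eps=\frac{g_k|C_k|}{\pi\rho^2}\ \mbox{ in }N_k(\rho),\qquad
\eps=\eta\ \mbox{ in }N(2\rho)\setminus N(\rho),\qquad \eps=1\ \mbox{ elsewhere}.
\end{equation}
Let $\tau(x)$ be the unit tangent at the point of the curves nearest to $x$. We define the averaged circulations
\[ \ell_k(A)=\frac1{\pi\rho^2}\int_{N_k(\rho)}A\cdot\tau. \]

\begin{lemma}\label{le:wire}\rm
For every divergence free $A\in H^1(N(h))$,
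\begin{align*}
\Big|\Pi(A)-\sum_kg_k\ell_k(A)^2\Big|&\le C\bar g\,\|\nabla A\|^2_{L^2(N(3\rho))}
+Ch^{-4}(\rho^2+\eta)|\log\rho|\,\|A\|^2_{H^1},\\
\sum_kg_k\ell_k(A)^2&\le C\bar g\,h^{-2}|\log\rho|\,\|A\|^2_{H^1}.
\end{align*}
Moreover, the minimizer $u$ satisfies
\begin{equation}\label{es:wireenergy}
\int_{N(2\rho)}\eps|A+\nabla u|^2+\frac12\int_{B\setminus N(2\rho)}|\nabla u|^2\le\Pi(A)+C\int_{N(2\rho)}|A|^2.
\end{equation}
\end{lemma}

\begin{proof}
We use tubular coordinates $(s,z)$, given by the arc length $s$ and a parallel normal frame. The volume element is $(1-\kappa\cdot z)\,ds\,dz$ with $|\kappa|\le1/h$, and $\tau=(1-\kappa\cdot z)^{-1}\partial_s$. The frame returns to itself up to a rotation of the disc, which affects nothing below. Thus $|N_k(\rho)|=\pi\rho^2|C_k|$ and $\ell_k(\nabla u)=0$. Projecting orthogonally onto the line spanned by $\tau$ in $L^2(N_k(\rho))$, we find
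\begin{equation}\label{eq:pythagoras}
\int_{N_k(\rho)}\eps|A+\nabla u|^2=g_k\ell_k(A)^2+\min_{c\in\R}\int_{N_k(\rho)}\eps|A+\nabla u-c\tau|^2.
\end{equation}
Radial integration in the normal discs gives
\begin{equation}\label{es:log}
\int_{N(3\rho)}|A|^2\le Ch^{-2}\rho^2|\log\rho|\,\|A\|^2_{H^1}.
\end{equation}
The second inequality of the lemma follows from this and the Cauchy--Schwarz inequality.

The functional that defines $\Pi(A)$ equals
\begin{equation}\label{eq:functional}
\int_{N(2\rho)}\big(\eps|A+\nabla u|^2-|A|^2-2A\cdot\nabla u\big)+\int_{B\setminus N(2\rho)}|\nabla u|^2.
\end{equation}
The restriction of $u$ to $N(4\rho)\setminus N(2\rho)$ has an extension $\tilde u$ to $N(2\rho)$ with
\[ \|\nabla\tilde u\|_{L^2(N(2\rho))}\le C\|\nabla u\|_{L^2(N(4\rho)\setminus N(2\rho))}. \]
To construct it, subtract the mean over each normal annulus, reflect radially, cut off, and add the mean back. Since $\diver A=0$, we may replace $u$ by $\tilde u$ in the term $A\cdot\nabla u$. This proves (\ref{es:wireenergy}). Together with (\ref{eq:pythagoras}) and (\ref{es:log}), it gives the lower bound for $\Pi$.

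For the upper bound we construct a competitor around each curve $x_k(s)$. Let $\alpha(s)$ be the average of $A$ over the ball of radius $\rho$ centered at $x_k(s)$. By the Cauchy--Schwarz and Poincar\'e inequalities,
\begin{gather*}
\rho^2\int|\alpha|^2ds\le C\int_{N_k(\rho)}|A|^2,\\
\rho^4\int|\alpha'|^2ds+\int_{N_k(2\rho)}|A-\alpha|^2\le C\rho^2\int_{N_k(3\rho)}|\nabla A|^2.
\end{gather*}
Let $c$ be the mean of $\alpha\cdot\tau$ over $C_k$, and let $\phi$ be the periodic primitive of $\alpha\cdot\tau-c$ with mean zero. Put
\[ u=-\chi(|z|/\rho)\big(\phi(s)+\alpha(s)\cdot(x-x_k(s))\big), \]
where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. In $N_k(\rho)$,
\[ A+\nabla u-c\tau=(A-\alpha)+c(\nabla s-\tau)-\big(\alpha'\cdot(x-x_k(s))\big)\nabla s, \]
and $|\nabla s-\tau|\le C\rho/h$. The last term of (\ref{eq:pythagoras}) is therefore at most
\[ C\bar g\int_{N_k(3\rho)}\big(|\nabla A|^2+h^{-2}|A|^2\big). \]
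Since $\int\phi^2ds\le h^{-2}\int|\alpha|^2ds$, the sheath contributes at most
\[ C\eta\int_{N_k(3\rho)}\big(h^{-2}\rho^{-2}|A|^2+\rho^2|\nabla A|^2\big). \]
Finally, $u$ is supported in $\overline{N(2\rho)}$ and $\int A\cdot\nabla u=0$, so the remaining terms of (\ref{eq:functional}) are non-positive. Summing over $k$ and using (\ref{es:log}), we obtain the upper bound.
\end{proof}

\subsection{Choosing the curves}
A single closed wire can measure any linear combination of values of the magnetic field. The next lemma shows this with polynomial control of the geometry.

\begin{lemma}\label{le:curves}\rm
There are positive constants $c_0,\nu_0$ with the following property. Let
\[ K=\{s\le|x|\le s+d\},\qquad K^+=\{s-d<|x|<s+2d\}\subset B_{r_1}\setminus D, \]
and let $0<\nu\le\min(d,\nu_0)$. Consider at most $1/\nu$ functionals
\[ \Lambda_k(E)=\sum_{i\le1/\nu}a_{ki}\cdot\curl E(x_i),\qquad x_i\in K,\quad|a_{ki}|\le1. \]
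Then there is a $\nu^{c_0}$-regular family of curves $C_k\subset K^+$ such that
\[ \Big|\Lambda_k(E)-\nu^{-10}\oint_{C_k}E\Big|\le C\nu^4\|E\|_{C^2(K^+)}. \]
\end{lemma}

\begin{proof}
For each $k$ and $i$ take a triangle, possibly degenerate, with a vertex at $x_i$, diameter $O(\nu^5)$ and vector area $\nu^{10}a_{ki}$. By Stokes' theorem, the circulation of $E$ around it is $\nu^{10}a_{ki}\cdot\curl E(x_i)+O(\nu^{15})\|E\|_{C^2}$.

Join consecutive points $x_i$ by polygonal paths with $O(1/d)$ edges that stay within $d/2$ of $K$. Traverse each path once in each direction, so that it contributes nothing. For every $k$ this gives one closed polygon that satisfies the estimate. The total number of vertices, counted with repetitions, is $n=O(\nu^{-3})$.

Now move the vertices one after another, each by at most $\nu^{20}$. By a volume count, each can be placed at distance at least $c\nu^{20}/n^3$ from the affine span of any three or fewer earlier ones. The circulations change by $O(\nu^{17})\|E\|_{C^1}$. Any four vertices now span a tetrahedron whose volume is at least a fixed power of $\nu$. The same is then true of the lengths of the edges, the distances between non-adjacent edges, and the sines of the angles. Rounding the corners by circular arcs, whose radius is a sufficiently high power of $\nu$, gives the required curves.
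\end{proof}

\subsection{Approximate invisibility}
We first make the form small by finitely many resonant wires. No control of the contrast is needed at this stage.

\begin{proposition}\label{pro:approx}\rm
For every $r_0<r<r_1$ and $\delta>0$, there is a scatterer in $B_r$ with conductor $D$ and $\|q\|\le\delta$.
\end{proposition}

\begin{proof}
Restriction of vacuum solutions to a smaller ball is compact and has norm at most one. Hence, for $r_0<s<r$, the form of the bare conductor on $\Va(B_s)$ is a norm limit of finite sums of terms $\pm\langle J,E\rangle^2$ with $J\in L^2(B_s)$. We cancel these terms one at a time, in successive shells. It suffices to prove the following: given a scatterer $(W_1,q_1)$ in $B_s$ and a radius $s'>s$, we can add material in $B_{s'}\setminus B_s$ so that the form is as close as we wish to $q_1\pm\langle J,\cdot\rangle^2$.

Take shells $K\subset K^+\Subset O\Subset B_{s'}\setminus\overline{B_s}$, with $K,K^+$ as in Lemma \ref{le:curves}. Let $\chi$ be a smooth radial function that increases from $0$ to $1$ within $K$, and put $f=\La(\chi GJ)$. This field is smooth and supported in $K$. Since $J-f=\La((1-\chi)GJ)$, we have
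\begin{equation}\label{eq:source}
\langle f,E\rangle=\langle J,E\rangle\ \mbox{ for }E\in\Va(B_{s'}),\qquad Gf=0\ \mbox{ in }B_s.
\end{equation}

Suppose that there are scatterers $(W_2,q_2)$ in $O$ with $q_2\to\pm\langle f,\cdot\rangle^2$ in norm. By (\ref{eq:reciprocity}) and (\ref{eq:source}), the map $W_2:\Va(O)\to\Va(B_s)$ tends to zero. Also $\langle f,W_1E\rangle=\langle Gf,\La W_1E\rangle=0$. Then (\ref{eq:multiple}) and (\ref{eq:union}) give what we want.

On $\Va(O)$ we have $\langle f,E\rangle=\omega^{-2}\langle\curl f,\curl E\rangle$. By Riemann sums and Lemma \ref{le:curves}, this functional is a norm limit of multiples of circulations. So it remains to approximate the form $\beta(\oint_{C_1}E)^2$, for one fixed curve $C_1$ and one real number $\beta\ne0$.

Use (\ref{eq:wires}) with $\eta=\rho\to0$, and write $g=g_1$, $\ell=\ell_1$. Let $n$ be the square of the norm of $\ell$ on $\Aa$. By (\ref{es:log}), $n\le C|\log\rho|$. On smooth fields $\ell$ tends to the circulation, which is unbounded on $\Aa$ because a curve has zero capacity. Thus $n\to\infty$, and $\ell/\sqrt n\to0$ weakly. For $1/(2n)\le\omega^2g\le2/n$, Lemma \ref{le:wire} gives
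\[ \Pi=g\ell^2+e_g,\qquad |e_g(A)|\le Cn^{-1}\|A\|_{H^1}^2. \]
The form $b_0-\omega^2e_g$ is invertible on $\Aa$. Let $Y_g$ solve $(b_0-\omega^2e_g)(Y_g,\cdot)=\ell$. Since $b_0$ differs from the scalar product by a compact form, $\ell(Y_g)=(1+o(1))n$ uniformly in $g$. By continuity we can choose $g$ in the above interval so that
\[ \frac1{\omega^2g}-\ell(Y_g)=\frac1\beta. \]

Let $A_1$ solve $(b_0-\omega^2e_g)(A_1,\cdot)=\omega^2e_g(E,\cdot)$. Then $\|A_1\|\le Cn^{-1}\|E\|$ and $|\ell(A_1)|\le Cn^{-1/2}\|E\|$. Put
\[ I=\beta\,\ell(E+A_1),\qquad A=IY_g+A_1. \]
Our choice of $g$ gives $I=\omega^2g\,\ell(E+A)$, so $A$ solves (\ref{eq:reduced}). Since $\|A\|\le Cn^{1/2}\|E\|$, formula (\ref{eq:reducedq}) yields
\[ q_2(E,E')=I\ell(E')+\omega^2e_g(E+A,E')=\beta\,\ell(E)\ell(E')+O(n^{-1/2})\|E\|\,\|E'\|. \]
Finally, $\ell$ tends to the circulation in the norm of the dual of $\Va(O)$.
\end{proof}

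\subsection{Improving the invisibility}
Once the form is small, it can be reduced further by weak wires, which cost little in $L^p$.

\begin{proposition}\label{pro:step}\rm
There are positive constants $k_0,d_0$ with the following property. Let $d\le d_0$, $r_0<r<r+10d<r_1$ and $e^{-1/d}\le\delta\le d^{k_0}$. Let $(W,q)$ be a scatterer in $B_r$ with $\|q\|\le\delta$. Then there is a permittivity $\eps^\sharp$, equal to $1$ outside $\{r+d<|x|<r+10d\}$, whose union with the given medium is a scatterer $(\tilde W,\tilde q)$ in $B_{r+10d}$ with these properties.
\begin{itemize}
\item[(a)] $\|\tilde q\|\le\delta d$.
\item[(b)] $1/2\le\eps^\sharp\le1$ outside a set of measure at most $\delta^2d^{-k_0}$. On that set, $\eps^\sharp$ and $1/\eps^\sharp$ are at most $\delta^{-1}d^{-k_0}$.
\item[(c)] If $\|E\|\le1$, then $\tilde WE=W(E+E')+W^\sharp$, where $\|E'\|_{\Va(B_r)}\le\delta^{1/4}$ and
\[ \int_B|\curl W^\sharp|^2+\eps^\sharp|W^\sharp|^2\le\delta^{1/2}. \]
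Moreover $|W^\sharp|\le\delta^{1/4}$ in $B_r$ and in $B_{r_1}\setminus B_{r+21d/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
The exponents $k_1,\dots,k_5$ below are fixed in this order. Then $k_0$ is taken large and $d_0$ small. Put
\[ K'=\{r+2d\le|x|\le r+3d\},\qquad K=\{r+7d\le|x|\le r+8d\}. \]
Let $E\in\Va(B_{r+10d})$. The components of $E$ and of $\curl E$ solve the Helmholtz equation, and $E=\omega^{-2}\curl\curl E$. Cutting off and using a fundamental solution, we get
\[ \|E\|_{L^2(B_r)}\le d^{-k_1}\|E\|_{L^2(K')},\qquad
\|E\|_{L^2(B_{r+4d})}\le d^{-k_1}\|\curl E\|_{L^2(K)}. \]
We may also assume the interior estimate $\|E\|_{C^2(B_{r+19d/2})}\le d^{-k_1}\|E\|$.

\emph{A layer that fixes the sign.} Put $\eps^\sharp=1-b$ in $K'$, where $b=\omega^{-2}\delta d^{-2k_1}$. By a Neumann series this is a scatterer in $\{r+d<|x|<r+4d\}$. Its scattered field is $O(b)\|E\|$ in $H(\mathrm{curl})$, and its form is
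\[ q'(E)=-\omega^2b\int_{K'}|E|^2+O(b^2)\|E\|^2. \]
By the choice of $b$, the form $Q(E)=b\int_{K'}|E|^2-\omega^{-2}q(E)$ satisfies
\[ 0\le Q(E)\le\delta_1\|\curl E\|_{L^2(K)}^2,\qquad \delta_1=\delta d^{-k_2}. \]

\emph{Wires that produce $Q$.} We may regard $Q$ as a form in $\curl E|_K$. Composing with an orthogonal projection, we extend it to a non-negative form on $L^2(K)$ with the same bound. Let $\nu=d^{k_3}$. Divide $K$ into $O(\nu^{-3/4})$ pieces of diameter at most $\nu^{1/4}$, and replace $\curl E$ on each piece by its value at one point. Diagonalizing the resulting matrix, we obtain
\[ Q(E)=\delta_1\sum_k\Lambda_k(E)^2+O(\delta_1\nu^{1/4})\|E\|^2_{C^2(K^+)}, \]
with $\Lambda_k$ as in Lemma \ref{le:curves}. That lemma gives an $h$-regular family of curves, with $h=\nu^{c_0}$. Put $g_k=\delta_1\nu^{-20}$. For $k_3$ large,
\begin{equation}\label{es:quadrature}
\Big|Q(E)-\sum_kg_k\Big(\oint_{C_k}E\Big)^2\Big|\le\delta d^2\|E\|^2.
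\end{equation}

Around these curves define $\eps^\sharp$ by (\ref{eq:wires}), with
\[ \rho=\delta,\qquad \eta=\delta d^{k_4}. \]
Property (b) is then immediate. Since $|\log\rho|\le1/d$, we can fix $k_4$ so that the error containing $\eta$ in Lemma \ref{le:wire}, for $A=E$, is at most $\delta d^2\|E\|^2$. As $E$ is smooth, both $\|\nabla E\|_{L^2(N(3\rho))}$ and $\ell_k(E)-\oint_{C_k}E$ are bounded by $\rho\|E\|$ times a fixed power of $1/d$. Hence Lemma \ref{le:wire} and (\ref{es:quadrature}) give
\[ |\Pi(E)-Q(E)|\le(2\delta d^2+\delta^2d^{-k_5})\|E\|^2,\qquad |\Pi(A)|\le\delta d^{-k_5}\|A\|_{H^1}^2. \]
The second inequality holds for all divergence free $A\in H^1(N(h))$.

So (\ref{eq:reduced}) is solved by a Neumann series, and the wires form a scatterer in $\{r+5d<|x|<r+10d\}$. After enlarging $k_5$, its form $q''$ has norm at most $\delta d^{-k_5}$, and
\[ |q''(E)-\omega^2\Pi(E)|\le\delta^2d^{-k_5}\|E\|^2. \]
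By (\ref{es:wireenergy}) and (\ref{es:log}), and since $\int_{N(2\rho)}\eps^\sharp$ is at most $\delta$ times a fixed power of $1/d$, the energy of its scattered field is at most $\delta d^{-k_5}\|E\|^2$.

\emph{The union.} The norms of $q$, $q'$ and $q''$ are all at most $\delta d^{-k_5}$, and their domains are at distance at least $d$ from each other. We apply (\ref{eq:multiple}) and (\ref{eq:union}) twice. By (\ref{eq:reciprocity}), each of the three incident fields differs from $E$ by at most $C\delta d^{-k_5-3}\|E\|$. Therefore
\[ \tilde q=q+q'+q''+O(\delta^2d^{-2k_5-3})=O(\delta d^2+\delta^2d^{-2k_5-3}). \]
This proves (a) when $k_0$ is large and $d_0$ is small. For (c), let $W^\sharp$ be the sum of the fields scattered by the layer and by the wires. On its own shell each of them is controlled by its energy bound, and on the other regions in question by (\ref{eq:reciprocity}).
\end{proof}

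\subsection{Proof of Theorem \ref{th:cloak}}
Put
\[ d_j=2^{-j},\qquad \delta_j=2^{-j(j-1)/2},\qquad s_j=r_1-20d_j. \]
Then $\delta_{j+1}=\delta_jd_j$ and $s_{j+1}=s_j+10d_j$. The numerical hypotheses of Proposition \ref{pro:step} hold for all $j\ge j_0$, if $j_0$ is large. Proposition \ref{pro:approx} gives a scatterer in $B_{s_{j_0}}$ with conductor $D$ and $\|q\|\le\delta_{j_0}$. Applying Proposition \ref{pro:step} repeatedly, we obtain scatterers $(W_j,q_j)$ in $B_{s_j}$, with permittivities $\eps_j$ and $\|q_j\|\le\delta_j$. We set $\eps_j=1$ in $D$.

Let $\eps$ be the pointwise limit of the $\eps_j$. It equals $\eps_j$ in $B_{s_j+d_j}$, and it equals $1$ outside $B_{r_1}$. By (b), for $1\le p<2$,
\[ \int_{B_{r_1}}(\eps^p+\eps^{-p})\le C+2\sum_j\delta_j^{2-p}d_j^{-3k_0}<\infty. \]

We next pass to the limit in the fields. Write $\|W\|_*^2=\int_B|\curl W|^2+\eps|W|^2$, and let $m_j$ be the norm of $W_j$ from $\Va(B_{s_j})$ to this norm. It is finite, because $\eps$ is integrable and $W_jE$ is bounded where $\eps\ne\eps_j$. By (c), for $E\in\Va(B_{s_{j+1}})$,
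\[ \|W_{j+1}E-W_jE\|_*\le C(1+m_j)\delta_j^{1/4}\|E\|. \]
Since $\sum\delta_j^{1/4}<\infty$, the $m_j$ are bounded, and $W_jE$ converges in $\|\cdot\|_*$ to a field $WE$ for every $E\in\Va(B_{r_1})$. By (\ref{eq:reciprocity}), $WE=0$ for $|x|>r_1$.

Let $E$ be a vacuum solution in $U$. Near $\overline{B_{r_1}}$, the field $E+W_jE$ is in $H(\mathrm{curl})$, vanishes in $D$, and is smooth for $|x|>s_j$. It can therefore be approximated in the energy norm by smooth fields that vanish near $D$. Hence $E+WE\in X(U)$. By (\ref{eq:reciprocity}), the fields $E+W_jE$ are uniformly bounded on the sets where $\eps_j\ne\eps$. Also $\eps_j\to\eps$ in $L^1$. So we can pass to the limit in (\ref{eq:weak}). Thus $E+WE$ is a solution for $(\eps,1,0,D)$, and it has the Cauchy data of $E$.

Conversely, let $E$ be a solution for $(\eps,1,0,D)$ in $U$. Choose $r_2>r_1$ with $\overline{B_{r_2}}\subset U\cap B$, and $\zeta\in C_0^\infty(B_{r_2})$ equal to $1$ near $\overline{B_{r_1}}$. The field $f=\La((1-\zeta)E)$ is smooth and supported in the support of $\nabla\zeta$. Let $E'$ be any vacuum solution near $\overline{B_{r_2}}$. Test the equation for $E$ with $\zeta(E'+WE')$, test the equation for $E'+WE'$ with $\zeta E$, and subtract. Only the terms with $\nabla\zeta$ remain, and $WE'=0$ on their support. The result is $\langle f,E'\rangle=0$.

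Taking $E'=G(\cdot,x)e$, we conclude that $Gf=0$ for $|x|>r_2$. Extend $Gf$ by zero. Then $(1-\zeta)E-Gf$ is a vacuum solution in $U$ with the Cauchy data of $E$. The two Cauchy data sets are therefore equal. \hspace{\stretch{1}}$\Box$

\end{document}
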